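\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\stage}[1]{\smallskip\noindent\emph{#1}}

\title{\bf Flows of zero entropy: Differentiable models, invariant volume
and strict ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the realization of abstract flows by incompressible vector fields
and prove: (i) Every aperiodic ergodic flow of zero entropy is isomorphic to
the flow of a divergence-free $C^1$ vector field on $\T^{29}$, with Lebesgue
measure. This answers, in zero entropy, von Neumann's question on continuously
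differentiable models. (ii) The model can be taken strictly ergodic.
(iii) Every stationary process with a uniform finite marginal can be
simulated, for an arbitrarily long time, by an incompressible flow whose
Lipschitz constant depends on the alphabet and on the accuracy, but not on the
memory of the process.
\end{abstract}

\section{Introduction}

The \emph{realization problem} goes back to von Neumann (1932), who suggested
that a measure-preserving flow should be isomorphic to a continuous one, and
perhaps to a continuously differentiable one. The topological half has a
strong answer. By the work of Jacobs (1970) and of Denker and Eberlein (1974),
which carries the Jewett--Krieger theorem over to flows, ergodic flows have
strictly ergodic models on compact metric spaces. In the differentiable half
one asks for a compact manifold and an invariant volume, and then the entropy
must be finite (Kushnirenko, 1965). The classical general theorems, stated
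mostly for transformations, give up one of the requirements: differentiability
(Lind and Thouvenot, 1977), the volume (the same paper; Quas and Soo, 2016) or
compactness (Arnoux, Ornstein and Weiss, 1985). The method of Anosov and Katok
(1970) meets all of them, for systems with fast periodic approximations (see
Fayad and Katok, 2004). In class $C^\infty$ there are further obstructions: a
recent preprint (OpenAI, 2026) constructs a transformation of zero entropy
with no $C^\infty$ volume-preserving model. Its argument uses second
derivatives and leaves class $C^1$ open.

Our results are of two kinds. First, every aperiodic ergodic flow of zero
entropy has a $C^1$ model on one fixed torus, in which the volume is the
\emph{only} invariant probability. No approximation property is assumed, and
no bound on the growth of the number of names. Second, we prove the
finite-time statement on which this rests: the memory of a stationary process
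is no obstacle to its simulation by a Lipschitz incompressible flow. We do not
treat positive entropy, and we have not tried to lower the dimension.

The difficulty is the following. Let $h_j$ be the entropy of a block of length
$2^j$. Decoding blocks from a compressed form, one scale after another, costs
$\sum_j2^{-j}h_j$ per unit time, and this series can diverge in zero entropy.
We pay instead only for the mutual information $2h_j-h_{j+1}$ between adjacent
blocks, for which the series telescopes. The remaining digits are carried by a
single linear motion shared by all scales.

Several ideas are borrowed. The limit is built by successive conjugations, as
in Anosov and Katok (1970), and unique ergodicity comes from equidistributing
all orbits of the approximants, as in Fathi and Herman (1977). Improving a
joining until it is an isomorphism is the approach of Burton and Rothstein
(1977). Lemma~\ref{gate} is a form of the random binning of Slepian and Wolf
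(1973). The thin margins that protect digits are in the spirit of the fat
horseshoe of Bowen (1975), and our clock slows orbits as the flows of
Kochergin (1975) do.

\section{Preliminaries}

Flows $(X,\mu,(T_t))$ are measurable, on a standard probability space. Their
entropy is that of $T_1$. We use the following conventions.
\begin{itemize}
\item $\T=\R/\Z$, and tori carry Lebesgue measure. A \emph{field} is a
divergence-free Lipschitz vector field, possibly depending on a time
$\sigma\in[0,1]$. Its norm $\|u\|$ is the larger of $\sup|u|$ and its
Lipschitz constant in \emph{all} variables, time included. The flow of an
autonomous field $Z$ is $Z^t$.
\item The \emph{$\theta$-core} of a box is obtained by removing a fraction
$\theta$ at both ends of each side.
\item Laws are compared in total variation, and $I(\cdot\,;\cdot)$ is mutual
information. The \emph{depth} of a digit of $x\in[0,1)$ is its position in the
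expansion of $x$. Constants $C,c>0$ change from line to line.
\end{itemize}

\begin{defi}[Moves]
A \emph{move} is the time-one map of a field $u$ with $\|u\|\le1$ that
vanishes near $\sigma=0,1$. Its \emph{amplitude} is
$\sup(|u|+|\partial_\sigma u|)$. A product of $p$ moves has \emph{cost} $p$.
\end{defi}

By subdividing time, the time-one map of a field $u$ has cost at most
$C(1+\|u\|)$. A homothety of ratio $a\le1$ turns a move into a move of
amplitude at most $2a$. A product of $p$ moves is the time-one map of a field
of norm at most $Cp^2$. Multiplying a field by a function of coordinates that
it does not move keeps it divergence-free. We need four standard facts.

\begin{itemize}
\item[\bf F1] A smooth embedding of finitely many disjoint closed boxes of an
open box (or of $\R^d$), $d\ge2$, into that box, which preserves volume and
orientation, is the end of a compactly supported volume-preserving isotopy
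(Moser, 1965; Anosov and Katok, 1970).
\item[\bf F2] A permutation of a finite product $A\times A'$ is a product of
three that change only the first, the second and the first coordinate. Hence a
permutation of $\{0,1\}^k$ is a product of $2k$ that change only the bit
$k,\dots,1,1,\dots,k$, respectively (Bene\v s, 1965).
\item[\bf F3] A doubly substochastic matrix is an average of partial
matchings. A real matrix with integer row and column sums can be rounded
entrywise without changing these sums.
\item[\bf F4] Let the flow be aperiodic, $\mathcal A$ a finite partition,
$\alpha\in\R^d$ and $q,L,\delta>0$. There is $\rho:X\to\T^d$ such that, off a
set of measure $\delta$, $\rho(T_tx)=\rho(x)+t\alpha$ for all $|t|\le L$, and
whose first $q$ binary digits are within $\delta$ of being uniform and
independent of $\mathcal A$. Indeed, take a tall Rokhlin tower (Lind, 1975),
split its base into finitely many sets with nearly constant
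$\mathcal A$-names, let $\rho$ be uniform on each, and extend it along orbits.
\end{itemize}

\section{Results on realization}

\begin{theo}[Strictly ergodic $C^1$ models]\label{main}
Let $(X,\mu,(T_t))$ be an aperiodic ergodic flow of zero entropy. There is a
divergence-free $C^1$ vector field $v$ on $\T^{29}$ such that:
\begin{itemize}
\item[\bf(a)] The flow of $v$, with Lebesgue measure, is isomorphic to
$(X,\mu,(T_t))$.
\item[\bf(b)] Lebesgue measure is its only invariant probability. In
particular, every orbit is dense.
\end{itemize}
\end{theo}

\begin{rema}
The theorem covers all aperiodic ergodic flows with pure point spectrum, all
Gaussian flows with continuous singular spectral measure, and all special
flows over aperiodic ergodic transformations of zero entropy. Thus every
aperiodic Kakutani class of zero entropy contains a strictly ergodic
incompressible $C^1$ flow on $\T^{29}$.
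\end{rema}

\section{Results on simulation and rearrangement}

\begin{theo}[Simulation]\label{sim}
For each $\delta>0$ there are a constant $C$, a base $B$ which is a power of
two, depths $d_1<d_2<\cdots$ with $d_m\le Cm$, and an infinite set of
\emph{admissible} lengths with bounded ratios of consecutive elements, with
the following property. For $\xi\in\T^{13}$, let $\pi_m(\xi)$ be the word of
the base-$B$ digits of $\xi_1$ at depths $d_1,\dots,d_m$. Let $m$ be
admissible, let $(w_j)$ be a stationary process with $w_0$ uniform on the
words of length $m$, and let $K\ge1$. Then there are a smooth autonomous field
$Z$ on $\T^{13}$ and a coupling of a uniform point $\xi$ with $(w_j)$ such
that
\[
\|Z\|\le Cm,\qquad
\frac1K\sum_{0\le j<K}\mathbb P\bigl(\pi_m(Z^j\xi)\ne w_j\bigr)\le\delta .
\]
\end{theo}

The point is that $C$ depends neither on $K$ nor on the process. The next
result serves to set the initial condition of such a simulation.

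\begin{theo}[Loading]\label{load}
Fix $d$ and $\theta>0$. For $k$ large, let $\pi$ permute by translations the
dyadic cubes of side $2^{-k}$ of $\T^d$. There is a smooth field $U$ on
$\T^d\times\T^6$, vanishing near $\sigma=0,1$, with $\|U\|\le C(d,\theta)k$,
whose time-one map equals $\pi\times{\rm id}$, up to an arbitrarily small
uniform error, outside the \emph{layers}
\[
\bigl\{y:\ {\rm dist}(2^ly_c,\Z)<\theta\text{ for some coordinate $c$ and some }
l\in\{0,k,4k\}\bigr\}.
\]
\end{theo}

\section{Proofs on rearrangement}

\begin{lemm}[Turns and shifts]\label{turn}
Let $0<\theta<1/4$. With moves supported in the open unit square, at cost
$\theta^{-C}$, one can
{\bf(a)} rotate the $\theta$-core by a quarter turn;
{\bf(b)} for any $\alpha\in[0,1)$, send $(x,e)$ to $(\{x+\alpha\},e)$ whenever
$x,\{x+\alpha\},e\in[\theta,1-\theta]$.
\end{lemm}

\begin{proof}
On $[-1,1]^2$ let $r=(x^p+e^p)^{1/p}$, with $p$ even, of order $1/\theta$, and
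such that $r\le1-\theta$ on the core. The Hamiltonian field of $r^2$ is
homogeneous of degree one, commutes with the quarter turn and has Lipschitz
constant $O(p)$. Its orbits have a common period, bounded in $p$. Multiply it
by a cutoff in $r$ and flow for a quarter period. This gives (a), and also
half turns of rectangles. For (b), give a half turn to each of the two
rectangles separated by $x=1-\alpha$, and then to the square. A rectangle
narrower than $\theta$ is skipped.
\end{proof}

\begin{lemm}[Routing]\label{route}
Let $n=2^k$ and let $\pi$ be a permutation of $\{0,\dots,n-1\}$. Divide
$\R^6$, with coordinates $(x_1,\dots,x_5,e)$, into cubes of side $1/n$. There
is a map of cost $Ck+\theta^{-C}$ which translates by $(\pi(i)-i)/n$, along
$x_1$, the $\theta$-core of every cube in the \emph{slab}
$[i/n,(i+1)/n]\times[0,1]^4\times\R$, and fixes pointwise the $\theta$-cores of
all other cubes. Its moves are supported in $[-C,C]^5\times\R$ and are
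$1/n$-periodic in $e$. They form $C$ consecutive \emph{strings}. In each
string the field is $u_0+u_1$, where $u_0$ does not depend on $\pi$ and is
periodic in time with bounded period, and $u_1$ has amplitude at most
$Cn^{-1/2}$.
\end{lemm}

\begin{proof}
\stage{1st stage: A hyperbolic map inside $\R^5$.}
Write points as $(p,q,t)\in\R^2\times\R^2\times\R$. A double turn is
contractible in $SO(3)$. So there is a smooth $R:\R^2\to SO(3)$, with
$R(0)={\rm id}$, equal on a given annulus to the rotation by $2\arg p$ about
the $t$-axis. Apply $R(\sigma\chi(|p|)\chi(|(q,t)|)p)$ to $(q,t)$, where
$\chi$ is a wide cutoff. This is a compactly supported volume-preserving
isotopy. On a thickened torus its end adds $2\arg p$ to $\arg q$ and fixes
$\arg p,|p|,|q|,t$. Compose with the map obtained by exchanging $p$ and $q$.
We get a map $A$ of bounded cost which, in a volume-preserving chart
$(\R^2/L\Z^2)\times[-1,2]^3$, equals
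$\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)\times{\rm id}$.
Let $x_1,x_2$ be its expanding and contracting coordinates. For $L$ large,
every rectangle of area at most $4$ with sides along these axes injects into
the torus, because a power of $A$ gives it bounded diameter. By F1, a fixed
map carries $[0,1]^5$ to the unit cube of this chart.

\stage{2nd stage: Reduction.}
By F2, $\pi$ is the product of a permutation that preserves parity and of two
that exchange some pairs $(2i,2i+1)$. The latter are given by
Lemma~\ref{turn}(b) in the plane $(x_1,e)$, with a cutoff of width $\theta/n$
in $x_2,\dots,x_5$. Every permutation is a product of two involutions. So we
may assume that $\pi$ is an involution moving slabs of only one parity.

\stage{3rd stage: Bringing partners together.}
In the plane $(x_1,x_2)$ these slabs are the $1/4$-cores of a row of $n/2$
cells of size $(2/n)\times2$. A power of $A$, of order $k$, makes both sides
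of the cells of order $n^{-1/2}$. Group the cells in horizontally adjacent
pairs, and divide each union anew into an upper and a lower cell. By F1, at
bounded cost, we can send the two old $1/4$-cores to the two new ones with
linear part ${\rm diag}(2,1/2)$, in an order chosen freely for each pair.
Repeat until the row has become a column, inserting $A^{-1}$ to keep the shape
of the cells bounded. Then make the opposite pass. By F2, the result is an
arbitrary permutation of the slabs by translations.

Place the slabs paired by $\pi$ in adjacent cells. At cost $\theta^{-C}$, a
planar Hamiltonian flow translates them towards each other until their
distance is $2\eta$ times their width, where $\eta=c\theta^3$. Now undo the
initial power of $A$. Call $g$ the map constructed so far. It does not involve
$e$, and we have no control on it outside the slabs.

\stage{4th stage: An exact exchange.}
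Rescale $(x_1,e)$ by $n$, so that a pair occupies $\eta\le|x_1|\le1+\eta$. The
sheet $|x_1|<\eta$ may contain images of other cores, but these have
${\rm dist}(e,\Z)\ge\theta$. Let $\kappa$ be the map at time $C/\theta$ of the
Hamiltonian $x_1\chi(x_1/\theta)\sin^2(\pi e)$, with $\chi$ a cutoff supported
in $(-1,1)$. Where $\chi=1$, we have $|\dot e|=\sin^2(\pi e)$ and
$x_1\sin^2(\pi e)$ is conserved. Hence $\kappa$ sends those foreign points
into ${\rm dist}(e,\Z)<\theta/4$. It fixes the cores in the pair.

Let $h$ exchange the two slabs by three half turns, supported in
$|x_1|<1+\eta$, ${\rm dist}(e,\Z)>\theta/4$, and cut off inside $(0,1)^4$ as
in the 2nd stage. We cut off $\kappa$ outside $[0,1]^4$, and treat all pairs
at once. The support of $h$ misses the images under $\kappa g$ of all foreign
cores. So $g^{-1}\kappa^{-1}h\kappa g$ is the required map. Apart from
$A^{\pm1}$ and the fixed map of the 1st stage, all its moves have amplitude at
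most $Cn^{-1/2}$. Padding with identities makes the occurrences of $A^{\pm1}$
periodic within each pass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{load}]
By F2, $\pi$ is a bounded product of permutations that change one coordinate.
Sorting by merges of adjacent blocks, we may also assume that each acts inside
an interval of a fixed small dyadic length. Apply Lemma~\ref{route}, rescaled
so that its cubes have side $2^{-4k}$, to this coordinate and five coordinates
of $\T^6$. Boundedly many successive applications cover the latter. The moves
that depend on the permutation have amplitude at most $C2^{-2k}$. We may
therefore let them depend on the cube of the other $d-1$ coordinates, through
cutoffs of width $\theta2^{-k}$. The cost is $Ck$.

Plain concatenation would give norm $Ck^2$, which we avoid by using the last
coordinate $\vartheta$ as a timer. Write a string as $u_0+u_1$ on $[0,p]$,
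with $u_0$ of period one and $p\le Ck$ an integer, and extend $u_1$ by zero.
Put $\vartheta_0=\{\vartheta-p\sigma\}$, and let $\chi$ be a cutoff in $(0,1)$
equal to one on $[\theta,1-\theta]$. The field
\[
p\,\partial_\vartheta+p\,u_0(\vartheta)
+p\,\chi(\vartheta_0)\,u_1(\vartheta_0+p\sigma)
\]
has norm at most $Cp+Cp^22^{-2k}\le Ck$. Where $\chi(\vartheta_0)=1$, it runs
the string from time $\vartheta_0$ to $\vartheta_0+p$ and restores
$\vartheta$. Precede it by the run from $0$ to $\vartheta_0$, and follow it by
the run from $\vartheta_0+p$ back to $p$. With the same cutoff, these have
bounded norm. Finally concatenate the boundedly many pieces and mollify.
\end{proof}

\section{Proofs on simulation}

We first build a reversible program on strings of digits. We then execute it
by moves, and finally make it autonomous. Constants may depend on the base $B$
unless called absolute. It suffices to reach accuracy $C\delta$ with $C$
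absolute.

\subsection{Couplings as reversible programs}

An \emph{instruction} acts on one string of digits, its \emph{target}. A
\emph{shift} adds to a target of length $n$, modulo $B^n$, a function of the
other digits. A \emph{key instruction} permutes the values of the last $k$
digits of the target. Here the \emph{key length} $k$ is a function of the
digits outside the target, and the permutation is a function of all digits
except those $k$.

\begin{lemm}[Gate]\label{gate}
Let $N=B^n$, $F=B^g$, and let $P$ be a law on $\Z_N^2$ with uniform marginals
and mutual information $I$. Let $z,y,f$ be strings of lengths $n,n+7g,g$.
There are five instructions such that, for a uniform input, the initial and
final values of $z$ have joint law within $CnF^{-1/6}$ of $P$, and the key
lengths have mean at most $C(I+g)$.
\end{lemm}

\begin{proof}
The instructions are: add $h(y,f)$ to $z$; permute $f$; permute the last
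$k(f)$ digits of $y$; permute $f$; add $h'(y,f)$ to $z$. The first $6g$ digits
of $y$, the \emph{seed}, never change. We choose the instructions at random,
independently for each seed. Fix a seed, and let $y$ denote the other $n+g$
digits.

Let $\rho=N^2P\le N$. The \emph{class} of $(u,v)$ is
$k=g+\lceil\log_B^+\rho(u,v)\rceil$. Let $P_k$ be the restriction of $P$ to
class $k$, with mass $m_k$ and marginals $a_k/N$, $b_k/N$. Let
$\alpha_k,\beta_k$ be the normalized marginals. Put $k(f)=k$ for
$\lfloor Fm_k\rfloor$ values of $f$, and $k(f)=0$ for the values left over.
The bound on key lengths follows from $\sum P\log^+\rho\le I+1$.

Take all values of $h,h'$ independent and uniform. For a fixed intermediate
value $z$, the entries $u(y,f)=z-h(y,f)$ and $v(y,f)=z+h'(y,f)$ are
independent and uniform. Mark each $u$-entry by $k$ with probability $a_k(u)$,
and each $v$-entry with probability $b_k(v)$. For each $y$, and looking only
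at marks, permute the values of $f$ so that as many places with $k(f)=k$ as
possible receive a $u$-entry marked $k$. This is the second instruction. The
fourth is the inverse of the same sorting for the $v$-entries. The expected
fraction of places not correctly filled is at most $CnF^{-1/2}$. Fill these
with fictitious independent entries.

Fix now $f$, with $k(f)=k$, and the leading digits of $y$. We see $B^k$
independent entries $u_a$ of law $\alpha_k$, and $B^k$ entries $v_b$ of law
$\beta_k$. Delete from $P_k$ the pairs with
$\min(a_k(u),b_k(v))<F^{-1/4}$, a total mass of at most $CnF^{-1/4}$. What
remains of $P_k/m_k$ has density $r\le B^kF^{-1/2}$ with respect to
$\alpha_k\otimes\beta_k$, and both partial integrals of $r$ are at most one.
Let $\epsilon=F^{-1/6}$. In the matrix $r(u_a,v_b)/((1+\epsilon)B^k)$, delete
the rows and columns whose sum exceeds one. By Chebyshev's inequality, given
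$(u_a,v_b)$, the entry $(a,b)$ is deleted with probability at most
$CF^{-1/2}\epsilon^{-2}=C\epsilon$. Draw a partial matching by F3 and complete
it to a permutation. This is the third instruction. Call an input
\emph{successful} if it uses a matched pair of genuine entries. The expected
law of $(u,v)$ on successful inputs is at most $P$, and has mass at least
$1-CnF^{-1/6}$.

It remains to bound the fluctuations. There are $N^2F^2$ inputs per seed. The
number of successful ones that give a pair $(u,v)$ of class $k$ is at most the
number of $(y,f,y',f')$ such that $h(y,f)+h'(y',f')=v-u$ and $y,y'$ agree
outside the last $k$ digits. These events are pairwise independent, and their
expected number is $F^3B^k$. So the count has $L^2$ norm at most
$CF^4(1+\rho(u,v))$. We average over $F^6$ independent seeds and sum over
$(u,v)$. The law then differs from its expectation by at most $C/F$ in mean.
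Some realization is therefore as required.
\end{proof}

Put $g_i=\lceil2^{i/4}\rceil$, $n_0=1$ and $n_i=2n_{i-1}+24g_i$, so that $n_i$
has order $2^i$. The \emph{register} $R_i$ is a string of $n_i$ digits. For
$i\ge1$ it consists of four \emph{parts}, of lengths $n_{i-1}+7g_i$, $g_i$,
$n_{i-1}+15g_i$, $g_i$. We write $R_i=(Y,Y^*)$, with two parts in each. An
instruction of \emph{rank} $i$ depends only on $R_{\le i}$, and its target is
$R_{i-1}$, $Y$, or a part of $R_i$. Its \emph{work} is $g_i$ plus its key
length, if any.

\begin{lemm}[Network]\label{net}
Let $j$ be large, $i_0=\lfloor j/4\rfloor$, and let $U,V$ be uniform states of
$R_{<j}$ with an arbitrary joint law. There is a bijection of the states of
$R_{\le j}$,
\[
G={\rm Post}_j\cdots{\rm Post}_{i_0+1}\;{\rm Cen}\;
{\rm Pre}_{i_0+1}\cdots{\rm Pre}_j ,
\]
where ${\rm Pre}_i$ and ${\rm Post}_i$ consist of ten and five instructions of
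rank $i$, and ${\rm Cen}$ permutes the states of $R_{\le i_0}$, with the
following properties. For a uniform input, the initial and final states of
$R_{<j}$ have law within $4^{-j}$ of that of $(U,V)$, and the mean work is at
most $C(I(U;V)+g_j)$.
\end{lemm}

\begin{proof}
By induction on $i$ we realize the law of $(U_{<i},V_{<i})$, with an error
$\epsilon_i$, by a bijection on $R_{\le i}$. The register $R_{i_0}$ has at
least $g_{i_0}$ more digits than $R_{<i_0}$. So rounding by F3 gives
${\rm Cen}$, with $\epsilon_{i_0}\le B^{-g_{i_0}}$.

For the inductive step write $U_{<i}=(U',u)$ and $V_{<i}=(V',v)$, where $u,v$
are states of $R_{i-1}$. Write the bijection already built as
$c=(U',p)\mapsto(V',q)$. Change the target law by at most $\epsilon_{i-1}$ so
that $(U',V')$ has exactly the realized law. On the exceptional event of a
maximal coupling, draw $u$ and $v$ from their residual conditional laws given
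$U'$ and $V'$; this keeps both marginals uniform. Adjoin $c$, conditionally
independent of $(u,v)$ given $(U',V')$. Then $c$ is uniform, and the chain
rule gives
\begin{equation}\label{chain}
I(U_{<i};V_{<i})=I(U';V')+I(u;p\mid U')+I(q;v\mid V')+I(u;v\mid c).
\end{equation}

We use three gates. The first, depending on $U'$, acts on $(R_{i-1},Y)$ and
realizes the pair $(u,p)$. Let $Y_1$ be its output in $Y$. The third,
depending on $V'$, acts on $(R_{i-1},Y)$ and realizes $(q,v)$. Let $Y_2$ be its
input in $Y$. Modify $u$ and $v$, by maximal couplings given $c$, to account
for the errors of these gates. Adjoin $Y_1$ given $(c,u)$ and $Y_2$ given
$(c,v)$, independently, with their laws under uniform inputs. Given $c$, both
are uniform, they determine $u$ and $v$ respectively, and
$I(Y_1;Y_2\mid c)=I(u;v\mid c)$. The second gate, depending on $c$, acts on
$(Y,Y^*)$ and realizes $(Y_1,Y_2)$. The first two gates form ${\rm Pre}_i$ and
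the third is ${\rm Post}_i$.

We get $\epsilon_i\le\epsilon_{i-1}+Cn_iB^{-g_i/6}$, so all errors are below
$4^{-j}$ for $j$ large. The variables have at most $C2^j$ digits, so each
modification changes a mutual information by $O(1)$. Summing \eqref{chain}
over $i$ bounds the work.
\end{proof}

Let $\gamma_i=\lceil\frac12\sqrt{i+1}\,\rceil\le g_i$. A string is
\emph{$i$-guarded} if its first $\gamma_i$ digits are neither all $0$ nor all
$B-1$. Fix $j_0$ and let $m=\sum_{i<j_0}n_i$. These are the admissible
lengths, for $j_0$ large. Given networks $G_j$ for $j\ge j_0$, define programs
$\Phi_j$ on $R_{<j}$ by
\[
\Phi_j={\rm id}\quad(j\le j_0),\qquad \Phi_{j+1}=\Phi_j\,G_j\,\Phi_j\quad(j\ge j_0).
\]

\begin{lemm}[Program]\label{prog}
Let $(w(t))_{t\in\R}$ be stationary, with $w(0)$ uniform on the words of
length $m$. Let $\mathcal T_{j_0}=\{0\}$ and
$\mathcal T_{j+1}=\mathcal T_j\cup(\mathcal T_j+t_j)$, where
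$t_j>\max\mathcal T_j$. If $\Lambda$ and $j_0$ are large in terms of $B$ and
$\delta$, there are networks $G_j$ and sets of \emph{good} inputs of $\Phi_j$,
of density at least $1-\delta$, such that:
\begin{itemize}
\item[\bf(a)] For a good input of $\Phi_{j+1}$, both copies of $\Phi_j$ have
good inputs. Moreover, before and after each instruction of rank $i$ of $G_j$,
the string $R_{i-1}$ and the four parts of $R_i$ are $i$-guarded.
\item[\bf(b)] For a good input, $\Phi_j$ has total work at most $\Lambda2^j$.
\item[\bf(c)] A uniform good input of $\Phi_j$ can be coupled with $w$ so that
the inputs of the successive copies of $\Phi_{j_0}$ differ from
$(w(t))_{t\in\mathcal T_j}$ in a mean fraction at most $\delta$ of the places.
\end{itemize}
\end{lemm}

\begin{proof}
For $j\le j_0$ all inputs are good. Suppose that level $j$ is built, with
density $p_j$ of good inputs. With probability $p_j$, draw $w$ on both halves
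of $\mathcal T_{j+1}$, and for each half draw independently a good input from
the coupling (c). Otherwise draw two independent uniform bad inputs. Let $U$
be the image of the first input under $\Phi_j$, and let $V$ be the second.
Both are uniform. If $h_j$ is the entropy of $w$ on $\mathcal T_j$, then
\[
I(U;V)\le2h_j-h_{j+1}+\log2 .
\]
Take $G_j$ from Lemma~\ref{net}, and call an input of $\Phi_{j+1}$ good if (a)
and (b) hold. Let $o_j$ be the density of inputs that satisfy (a) but not (b).
The registers are uniform at every point of the program, so
\[
0\le p_j-p_{j+1}\le4^{-j}+C\sum_{i>j/4}B^{-\gamma_i}+o_j .
\]
Let $2^ja_j$ be the integral of the work of $\Phi_j$ over its good inputs.
Each input counted in $o_j$ has work above $\Lambda2^{j+1}$. Hence
\[
a_{j+1}+\Lambda o_j\le a_j+C2^{-j}(2h_j-h_{j+1}+g_j).
\]
This telescopes. Since $a_{j_0}=0$ and $h_{j_0}\le C2^{j_0}$, we obtain
$\sum o_j\le C/\Lambda$. So $\sum(p_j-p_{j+1})$ is as small as we wish.
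Finally, conditioning on goodness and correcting the marginals increases the
error in (c) by at most $C(p_j-p_{j+1}+4^{-j})$ at level $j$.
\end{proof}

\subsection{Execution by moves}\label{exec}

We execute $\Phi_J$ on $\T^{10}$, without any error for most points. There are
six \emph{still} coordinates, the first of which is called $S$, and two pairs
$(x^+,x^-)$, one for even and one for odd ranks. Let $\ell_i=\ell2^i$, where
$\ell$ is an absolute power of two such that $n_i+g_i\le\ell_i$. The register
$R_i$ is stored in \emph{slot $i$}, the depths $(8\ell_i,8\ell_i+n_i]$ of $S$.
These are the depths $d_1,d_2,\dots$ of Theorem~\ref{sim}. \emph{Station $i$}
consists of the depths $(11\ell_i,12\ell_i]$ of $S$.

A coordinate $x$ has an \emph{$i$-guard at depth $d$} if the digits after
depth $d$ form an $i$-guarded string. Then
${\rm dist}(B^dx,\Z)\ge B^{-\gamma_i}$. At rank $i$ we use Lemmas \ref{turn}
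and \ref{route} with $\theta=B^{-\gamma_i}/2$, so that $\theta^{-C}\le Cg_i$.

Suppose two coordinates have $i$-guards at depths $a<b$. Give a quarter turn
to all squares of side $B^{-a}$, and the opposite turn to all squares of side
$B^{-b}$. This \emph{exchanges} their digits of depth in $(a,b]$, at cost
$Cg_i$, and it is locally a translation. One of the two strings is
complemented, which preserves guards. We choose the sense so that register
digits are never complemented.

\stage{Conveyors.}
At each step $n=1,2,\dots$, the digits of $x^+$ rise by one place, those of
$x^-$ sink by one place, and the first digit of $x^+$ becomes the first of
$x^-$. By F1, a map of bounded cost does this whenever the first two digits of
$x^+$ and the first digit of $x^-$ differ from $0$ and $B-1$. At each time
divisible by $\ell_i$, in the pair of the parity of $i$, we exchange the
depths $(3\ell_i,4\ell_i]$ of $x^+$ and $x^-$. We call this \emph{wall $i$}.

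A wall sends back every digit that reaches it. So the digits between walls $i$
and $i+2$ circulate forever, as a bounded number of uncut \emph{tiles} of
length $\ell_i$. These always cover the depths $(4\ell_i,12\ell_i]$. The
\emph{offsets} of rank $i$ are $0$, $n_{i-1}$ and the ends of the four parts
of $R_i$ (only $0$ if $i=0$). They are at least $\gamma_i$ apart. Call an
initial point \emph{sound} if:
\begin{itemize}
\item the digits that circulate above walls $0$ and $1$ differ from $0$ and
$B-1$;
\item the tiles and the station of rank $i$ have $i$-guards at all offsets,
and so do the other still coordinates at the depths of the station;
\item all still coordinates have an $i$-guard at depth $8\ell_i+n_i$.
\end{itemize}
Soundness does not involve the registers. It fails with probability at most
$C\sum B^{-\gamma_i}$, with $C$ absolute. We fix $B$ so that this is below
$\delta$, and then $\Lambda$ as in Lemma~\ref{prog}.

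\stage{One instruction.}
An instruction of rank $i$ starts at a multiple of $\ell_i$. Its target is
exchanged into $x^-$, sinks for $7\ell_i$ or $3\ell_i$ steps, and is exchanged
into station $i$. It stays there for $M\ell_i$ steps, and then returns to its
slot through $x^+$. All the strings exchanged lie between the same two
offsets. So, for a sound point with a good input, every cut has its guard, and
tiles and station have all their guards again at the end.

At the station a \emph{job} is performed in the still coordinates. For a
shift, it is Lemma~\ref{turn}(b) in each square of side $B^{-11\ell_i}$. For a
key of length $k$ ending at depth $d$, it is Lemma~\ref{route} in each cube of
side $B^{k-d}$; the cubes are treated in a bounded number of periodic classes
with disjoint supports. The cost of a job is at most $C$ times its work, and
it displaces points by at most $CB^{-11\ell_i}$. We pad jobs so that their
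length depends only on digits outside the target. The map ${\rm Cen}$ of $G_j$
is executed at once, by Lemma~\ref{route} in the cubes of side $B^{-8\ell}$,
at cost $C2^{j/4}$.

\stage{The schedule.}
Let $W=10(M+16)$, let $Q\ge20W^2$ be a power of two, and let $D_j=Q\ell_j$.
The copies of $\Phi_j$ lie between consecutive multiples of $D_j$. The network
$G_j$, $j_0\le j<J$, is attached to each odd multiple $t_0$ of $D_j$. Its map
${\rm Cen}$ is executed at time $t_0$, and ${\rm Pre}_i$, ${\rm Post}_i$ in the
\emph{periods of rank $i$}
\[
(t_0-2W\ell_i,\;t_0-W\ell_i),\qquad(t_0+W\ell_i,\;t_0+2W\ell_i).
\]
The \emph{adjacent copy} of such a period is the copy of $\Phi_{i-1}$ that
contains it.

Let $i'<i$. Periods of rank $i'$ lie at a distance between $W\ell_{i'}$ and
$2W\ell_{i'}$ from $D_{i'}\Z$. If $\ell_i<4W\ell_{i'}$, they therefore miss
the periods of rank $i$. Otherwise they contain no multiple of $\ell_i$, and
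those that meet a period of rank $i$ belong to its adjacent copy. In
particular, no exchange of rank $i$ occurs during an instruction of lower
rank.

The schedule differs from the order of the program only in that instructions
of rank $i$ are moved past operations of their adjacent copy. These operations
involve only $R_{<i-1}$, which the instructions do not alter. The result is
unchanged, provided we express the dependence of each instruction on
$R_{<i-1}$ through the input $z$ of its adjacent copy.

Jobs obey a priority rule: \emph{at each step, a point undergoes one move of
its unfinished job of lowest rank.} By Lemma~\ref{prog}(b), the jobs of lower
rank take at most $C\Lambda2^i$ steps from a job of rank $i$, which itself
needs at most $C2^i$. We fix $M$ so large that every job ends in time.

Interruptions do no harm. Each completed operation of lower rank acts on the
still coordinates as a translation of $S$ by a multiple of $B^{-6\ell_i}$,
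constant on a neighborhood of radius $B^{-6\ell_i}/2$. An interrupted job of
rank $i$ keeps the point in this neighborhood, and its moves commute with the
translation.

\stage{The priority rule has bounded cost.}
Fix a step at which a target of rank $i$ is at its station. A \emph{context}
$c$ consists of a good input $z$ of the adjacent copy and of the digits of
$R_{i-1},R_i$ outside the target. It determines the job, the history of the
jobs of lower rank, and hence the move that is due. Call $c$ \emph{free} if no
job of lower rank is unfinished, and \emph{active} if, in addition, its own
job is unfinished.

For free contexts, the current state of $R_{<i-1}$ is the image of $z$ under
one and the same bijection, and its digits occupy places that depend only on
the step. Let $E_c$ be the set of points that show this state and the other
digits of $c$ at their places, with the guards that follow the slots up to $i$
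and the travelling strings of lower rank. For distinct free contexts, these
sets are at distance at least $\rho_i=B^{-9\ell_i}$.

The field of the move due for an active $c$ is a sum of disjointly supported
pieces, each of extent at most $CB^{-11\ell_i}$ in $S$. Multiply each piece by
a cutoff in the four conveyor coordinates. This gives a field of bounded norm,
equal to the required one within $\rho_i/10$ of $E_c$ and supported within
$\rho_i/3$ of $E_c$. If $c'$ is a free context of higher rank, then
$E_{c'}\subset E_c$ for some $c$ of rank $i$ that is free and not active. So
all these fields, over all ranks and active contexts, have disjoint supports.
Their sum has bounded norm, and it implements the rule for every sound point
with a good input.

\stage{Summary.}
Let $u_{0,n}$ generate the conveyor step and the job move of step $n$. For
$i\ge1$ and $2^i\mid n$, let $u_{i,n}$ generate the exchanges at time $n$ of
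the rank $i'$ with $\ell_{i'}=2^i$, and the map ${\rm Cen}$ if $n$ is an odd
multiple of $2^i=D_j$. We pad with identities, so that each operation has a
fixed place. The cost is at most $C2^{i/4}$. Instructions of rank $i'$ occur
only in networks $G_j$ with $j<4i'$. Their moves therefore depend only on $n$
modulo $D_{4i'}$, and they have amplitude at most $CB^{-3\ell_{i'}}$. Hence,
for $n,n'\in\Z/D_J\Z$,
\begin{equation}\label{reg}
\|u_{i,n}\|\le A\,2^{i/2},\qquad
|u_{i,n}-u_{i,n'}|\le A\,2^{i/2}4^{i-l}
\quad\text{if } n\equiv n'\ ({\rm mod}\ 2^l),\ l\ge i,
\end{equation}
where $A$ depends on $B,M,Q$, but not on $j_0$, $J$ or the process.

\subsection{An incompressible clock}

\begin{lemm}[Clock]\label{clock}
Given $\delta$, there are $C,\epsilon>0$ and durations
$1\le\tau_v\le C2^{(1-\epsilon)v}$ with the following property. Let $u_{i,n}$,
for $n\in\Z/2^p\Z$, $i<p$ and $2^i\mid n$, be fields on $\T^{10}$ that vanish
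near $\sigma=0,1$ and satisfy \eqref{reg}. There is an autonomous field on
$\T^{10}\times\T^3$, of norm at most $C(1+A)$, which is a skew product over a
flow on $\T^3$. Off a set of measure $\delta$, the orbits in $\T^3$ are
periodic and consist of \emph{laps} $n=1,\dots,2^p$. Lap $n$ lasts $\tau_v$,
where $2^v$ is the largest power of two dividing $n$. During it the fiber
undergoes the time-one maps of $u_{0,n},u_{1,n},\dots$, in this order.
\end{lemm}

\begin{proof}
Let $\epsilon$ be a small absolute constant, and let $\kappa$ be small in
terms of $\delta$. Put $I_0=[\delta/10,1-\delta/10]$, and let $I_{i+1}$ be the
$\kappa2^{-\epsilon i}$-core of the lower half of $I_i$. Let $\chi_i$ be a
cutoff equal to one on $I_i$ and supported in the lower half of $I_{i-1}$. Let
$r_i=2^{-\epsilon i}/4$, and let $\beta_i$ be rescalings of one bump, with
support in $|x|<r_i$ and equal to one on $|x|\le r_{i+1/2}$. Set
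\[
a(x,h)=1+\kappa\sum_{i=1}^p2^{(1-3\epsilon)i}\beta_i(x)\chi_i(h),\qquad
y=Y(x,h)=\int_0^ha(x,h')\,dh' .
\]
Then $|Y-h|\le C\kappa$, and $Y_x,Y_{xx}$ are bounded. In the coordinates
$(x,y,e)$ of $\T^3$ take the field $(1/a,\,Y_x/a,\,0)$, cut off by a function
of $h$ outside $I_0$. It is Hamiltonian in $(x,y)$, with Hamiltonian $h$. At a
point where $i$ is the last index that contributes to $a$, we have
\[
a\ge c2^{(1-3\epsilon)i},\qquad|a_x|\le C2^{(1-2\epsilon)i},\qquad
|a_h|\le C2^{(2-2\epsilon)i}.
\]
So $a_x/a^2$ and $a_h/a^3$ are bounded. Since $\partial_y=a^{-1}\partial_h$,
the field has bounded norm.

In the zones $O_i^\pm=\{r_{i+1}<\pm x<r_{i+1/2},\ h\in I_i\}$ the motion is a
translation with speed of order $2^{-(1-3\epsilon)i}$. There $y$ is affine in
$h$, and ranges over a length of order $2^{-3\epsilon i}$. In $O_i^+$, $i<p$,
we add a field tangent to $(y,e)$ which, during the passage, exchanges the
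cores of the two halves of $I_i$, for $e\in[\kappa,1-\kappa]$. By
Lemma~\ref{turn}(b) its norm is at most $C2^{C\epsilon i-i}$.

Let $b_i$ be the binary digits of $-n$ modulo $2^p$, and let
$H_n=I_p+\sum_{i<p}b_i|I_i|/2$. Then $H_n\subset I_i$ if $2^i\mid n$, and
otherwise $H_n$ misses the support of $\chi_i$. A point that starts at
$x=-1/2$ with $h\in H_n$ crosses $O_0^-,\dots,O_v^-$, then
$O_v^+,\dots,O_0^+$, where the bits $b_v,\dots,b_0$ are flipped (those of
index below $p$). It returns with $h\in H_{n+1}$, after the time
$\tau_v=1+\kappa\sum_{1\le i\le v}2^{(1-3\epsilon)i}\int\beta_i$. These orbits
fill a measure at least $1-\delta$.

On $O_i^-$, let $\sigma$ be the affine function of $x$ that runs from $0$ to
$1$. Take as fiber field $\dot\sigma\,u_{i,n}(\sigma)$ for $h\in H_n$, take
zero at the ends of $I_i$, and interpolate linearly in $y$. We have
$\dot\sigma\le C2^{-(1-4\epsilon)i}$. If $n,n'$ first differ at bit $l$, their
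intervals are at $y$-distance at least $c2^{(1-3\epsilon)i-(1+\epsilon)l}$,
and the same bound with $l=i$ holds at the ends of $I_i$. By \eqref{reg}, all
derivatives of the fiber field are at most $CA2^{-i/2+8\epsilon i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sim}]
We use the clock with $2^p=D_J$. The starting times of the copies of
$\Phi_{j_0}$ are determined by the $\tau_v$, and they form sets $\mathcal T_j$
as in Lemma~\ref{prog}. Let $L_0\le Cm$ be the duration of the laps
$1,\dots,D_{j_0}-1$, and let $L=L_0/\delta$. Apply Lemma~\ref{prog} to
$w(t)=w_{\lfloor t/L+\upsilon\rfloor}$, where $\upsilon$ is independent and
uniform on $[0,1)$. Then apply Section~\ref{exec} and Lemma~\ref{clock}.

The laps within $2W\ell_{j_0}$ of $D_{j_0}\Z$ take a fraction at most
$CW/Q+C2^{-\epsilon j_0}$ of the time, where $C$ depends only on the clock.
This is below $\delta$ if $Q$ and $j_0$ are large. During all other laps, for
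a sound point with a good input, $\pi_m$ reads the input of the current copy
of $\Phi_{j_0}$.

Over the periodic orbits of the clock, a uniform point is obtained by starting
at lap $1$ with a uniform fiber point, and flowing for a time $t$ uniform over
the period. For $J$ large, $[t,t+KL]$ lies in the first period with
probability at least $1-\delta$. By Lemma~\ref{prog}(c), the readings at the
times $t+jL$, $j<K$, then agree with $w(t+jL)$ up to a mean fraction
$C\delta$, with $C$ absolute. The latter sequence has the law of $(w_j)$. It
remains to multiply the field by $L$ and to mollify it.
\end{proof}

\section{Proofs on realization}

\subsection{The inductive step}

Write the points of $\T^{29}$ as
$(s,\varphi,r,\xi,\zeta)\in\T^3\times\T^{13}\times\T^{13}$. A \emph{stage}
consists of
\begin{itemize}
\item an accuracy $\delta$, a length $m$ admissible for it, with reading
$\pi=\pi_m$, and a uniformly distributed map $w$ from $X$ to the words of
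length $m$;
\item a period $N>0$ such that $T_{kN}$ is ergodic for all $k\ge1$, which
excludes only countably many values;
\item a smooth volume-preserving diffeomorphism $H$ of $\T^{29}$.
\end{itemize}
Its field is $v=H_*(\partial_s/N)$, and its \emph{window} is
$\{|s|<\delta\}$. Let $\Gamma$ be the least constant such that
$\|H_*U\|\le\Gamma\|U\|$ for all smooth autonomous fields $U$ that are
supported in the window, tangent to $(\xi,\zeta)$ and independent of
$\varphi$. The \emph{size} of the stage is $\Gamma m/N$.

The \emph{joining} $\lambda$ of the stage is the law of $(T_{Ns}x_0,H(z))$.
Here $z$ is uniform, $s\in[0,1)$ is its first coordinate, and $x_0$ has law
$\mu(\,\cdot\mid w=\pi(\xi))$. Its marginals are $\mu$ and Lebesgue measure. A
finite partition $\cQ$ of $\T^{29}$ is \emph{$\eta$-readable} if $\cQ\circ H$
agrees, off a set of measure $\eta$, with a function of
$(s,\varphi,r,\pi(\xi),\zeta)$. From now on $C$ is absolute.

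\begin{prop}\label{step}
Consider a stage, a finite partition $\cP$ of $X$, and an $\eta$-readable
partition $\cQ$ with atoms of diameter at most $\eta$, where $\eta\ge\delta$.
Let $\cQ^+$ be any finite partition, $F:\T^{29}\to[0,1]$ a $1$-Lipschitz
function, $q_0\ge1$, $\delta'\le\delta/2$ and $\epsilon>0$. There is a stage of
accuracy $\delta'$, period $N'>1/\epsilon$ and size at most $\epsilon$ such
that, with $\beta=C\sqrt\eta$:
\begin{itemize}
\item[\bf(a)] $v'=v+H_*V+R$, where $\|R\|\le\epsilon$,
$\|H_*V\|\le C(\delta)\Gamma m/N$, and $V$ is supported in the window and has
no $s$-component.
\item[\bf(b)] The laws of $(\cP,\cQ)$ under $\lambda$ and $\lambda'$ differ by
at most $\beta$.
\item[\bf(c)] $\cQ^+$ is $C\delta$-readable in the new stage.
\item[\bf(d)] Off a set of $\lambda'$-measure $\beta$: $\cP$ is a function of a
$0$-readable partition of the new stage; $\cQ$ is a function of $x\in X$ and
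of finitely many digits of $s'$; and the first $q_0$ binary digits of $s$ are
a function of $x$.
\item[\bf(e)] The average of $F$ over \emph{every} orbit of $v'$ is within
$\beta$ of $\int F$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $q\ge q_0$ so that $\cQ\circ H$ is, off measure $2\eta$, a function of
$\pi(\xi)$ and of the first $q$ bits of the other coordinates. We also ask
that $\cQ^+\circ H$ be, off measure $\delta$, a function of the first $q$ bits
of all coordinates. Choose $q'$ with $2^{q-q'}\le\delta$, and so large that
$\mu(\cP\circ T_t\ne\cP)\le\delta$ for $|t|\le\Delta=N2^{-q'}$. The new period
is $N'=KN$, where the integer $K$ will be very large.

\stage{1st stage: New coordinates.}
Let $p$ be an odd integer of order $1/\delta$, and fix $p$ disjoint intervals
in $(0,\delta)$. Let $\psi_i:\T\to[0,2]$ be smooth, with $\psi_i(u)=u$ on
$[\delta,1)$ and $\psi_i(u)-u\in\Z$ outside the $i$-th interval. Put
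\[
s'=r+\psi_1(s-Kr)/K,\quad\varphi'=s-Kr,\quad r'=\varphi,\quad
\xi'=\zeta,\quad\zeta'=\xi ,
\]
and let $\Psi$ send new coordinates to old ones. It preserves volume and sends
$\partial_{s'}/N'$ to $u=\partial_s/N+\partial_r/N'$.

The new reading $\pi'$ consists of bits of $\zeta_1$, at positions determined
by $\delta'$. Among those deeper than $q'$ fix a group $b=(e,b^*)$ of
$q'+14q'$ bits, and regard $e$ as a number in $[0,1)$. The bits of $\pi'$
deeper than $b$ are the \emph{name bits}. By F1, there is a volume-preserving
diffeomorphism in $(\varphi,\zeta)$ which, off measure $\delta$, exchanges
$b^*$ with the first $q'$ bits of these $14$ coordinates, by translations.
Follow it by the flow of $u$ for the time $N\hat e(\zeta)$, where $\hat e$ is
smooth and equals $e$ off measure $\delta$. The resulting map $g$ preserves
$u$, and its derivatives are bounded uniformly in $K$.

\stage{2nd stage: Simulation and loading.}
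Let $Z$ be given by Theorem~\ref{sim} for the process $(w\circ T_{Nj})$ and the
horizon $K$. The \emph{name} of $x$ lists the values of $\cP$ and $w$ at the
points $T_tx$, $t\in\Delta\Z\cap[-N,N']$. Since $T_\Delta$ has zero entropy,
$e^{o(K)}$ names carry a measure $1-\delta$. So we can choose an admissible
$m'=o(K)$ for which the name bits take at least $1/\delta$ times as many
values. Assign names to these values, with the right distribution up to
$C\delta$.

Let $k=\lceil C(\delta)mK\rceil$ exceed the depth of the name bits, and be such
that points in a cube of side $2^{-k}$ stay within $1/K$ of each other under
$Z$ for a time $K$. For each $e$, the name determines the sequence
\begin{equation}\label{seq}
w(T_{N(j-e)}x),\qquad0\le j<K,
\end{equation}
whose law is that of the simulated process. Theorem~\ref{sim} thus gives a
coupling of names with cubes of side $2^{-k}$ in $\xi$. Round it by F3. We get
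a permutation, depending on $e$, of the pairs (cube, name bits), such that the
itinerary $\pi(Z^j\xi)$ of the output agrees with the sequence \eqref{seq} of
the input name, up to a mean fraction $C\delta$. Let $L$ be the map that
Theorem~\ref{load} gives for it, with $\theta=\delta$, acting on
$(\xi,\zeta_1)$ and on six more coordinates of $\zeta$.

\stage{3rd stage: Winding and correction.}
Divide $[\delta,1-\delta]$ into $p$ equal intervals $J_i$. Write
$y=(\varphi,\zeta)$ and $f(r,y,\xi)=\int F\circ H\,ds$, and let $\bar f_i$ be
the mean of $f$ over $\{r\in J_i\}$. For $a\in\Z^{14}$ put
\[
d_i(\xi)=\sup_y\Bigl|\mathop{\rm avg}_{j/K\in J_i}
f\bigl(j/K,\;y+aj/K,\;Z^j\xi\bigr)-\bar f_i\Bigr| .
\]
We claim that $p^{-1}\sum_i\int d_i\le C\eta$ for some $a$ bounded
independently of $K$.

Approximate $f$ uniformly, within $\delta$, by a trigonometric polynomial in
$y$. Take $a=na_0$ with $1\le n\le P$, where $a_0$ is orthogonal to none of its
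nonzero frequencies. For such a frequency, and fixed $\xi$ and $i$, Bessel's
inequality on $\Z/K\Z$ bounds the sum over $n$ of the squared averages. The
bound does not depend on $P$ or $K$, once $K$ is large in terms of $P$. So,
for a fixed large $P$, some $n$ makes the total contribution of these
frequencies at most $\delta$.

The zero frequency is within $C\eta$, in $L^1$, of a function of
$(r,\pi(\xi))$ that is continuous in $r$, because $\cQ$ is readable and has
small atoms. Each $Z^j\xi$ is uniform, and $\pi(Z^j\xi)$ is coupled with
$w\circ T_{Nj}$ with mean error $\delta$. The ergodic theorem for $T_N$ now
proves the claim.

For each $i$, translate the grid of side $2^{-k}$ by $i/p$ in every
coordinate. Call a cube in $\xi$ \emph{$i$-bad} if $d_i>\sqrt\eta$ throughout.
These cubes have total measure $\beta_i$, with
$p^{-1}\sum\beta_i\le C\sqrt\eta$. On all other cubes $d_i\le2\sqrt\eta$ for
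$K$ large. Place arcs of lengths $\min(1,\beta_i+2^{2-k})$ end to end around
the circle of $\xi_1$. There is a permutation of cubes that moves a measure at
most $2\beta_i$, and under which the preimage of every $i$-bad cube lies over
the $i$-th arc. Let $C_i$ be the map given for it by Theorem~\ref{load}, with
$\theta=\delta$ and the same auxiliary coordinates, translated by $i/p$.

Let $E_i$ be the union of the translated layers and of the set over the $i$-th
arc. Outside $E_i$, the image under $C_i$ satisfies $d_i\le2\sqrt\eta$. Since
$p$ is odd, $2^li/p$ runs modulo one through all multiples of $1/p$. Hence
\begin{equation}\label{few}
\text{every point lies in $E_i$ for at most a fraction $C\sqrt\eta$ of the
indices $i$.}
\end{equation}

\stage{4th stage: The conjugacy.}
We define a smooth loop $G_t$ of diffeomorphisms in $(\varphi,\xi,\zeta)$. It
is the identity outside the $J_i$ and near their ends. In the first fraction
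$\delta$ of $J_i$ it runs the isotopy to $C_iL$, and then the flow of $KZ+a$,
so that on the $\delta$-core of $J_i$
\[
G_t=(KZ+a)^t\circ C_i\circ L .
\]
In the last fraction $\delta$ it flows back to $C_iL$ and undoes the isotopy.
Its generator is $U+\dot\vartheta(t)\,a$, where $U$ is tangent to
$(\xi,\zeta)$ and independent of $\varphi$, with $\|U\|\le C(\delta)mK$, and
the function $\vartheta$ depends only on $\delta$.

Let $\chi$ be smooth, with $\chi(s+1)=\chi(s)+1$ and $\chi(s)=\lfloor s\rfloor$
outside the window. Over $r\in J_i$, let $\hat G$ apply $G_\tau$, where
\[
\tau=r+\bigl(\psi_i(s-Kr)+\chi(s)-s\bigr)/K .
\]
Elsewhere let $\hat G$ be the identity. We set $H'=H\,\hat G\,g\,\Psi$.

The gradient of $\tau$ is at most $C(\delta)$, and $u\tau=\chi'(s)/N'$.
Therefore
\[
\hat G_*u=\frac{\partial_s}N+\frac{\chi'(s)}{KN}\,U(\tau)+
\frac{\partial_r+\chi'(s)\,\dot\vartheta(\tau)\,a}{KN}.
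\]
The middle term is $V$, and the last tends to zero in norm as $K\to\infty$.
This is (a). The map $\hat G$ is the identity on the image of the new window
under $g\Psi$. On the fields that define $\Gamma'$, the map $\Psi_*$ increases
norms by a factor at most $C(\delta)$, because these fields do not depend on
$\varphi'$. So $\Gamma'$ is bounded uniformly in $K$, and the new size
$\Gamma'm'/(KN)$ tends to zero.

Finally, take $\rho:X\to\T\times\T^{14}$ from F4, with $\alpha=(1/N,a/N')$,
for times up to $N'$, and for a fine partition $\mathcal A$ that refines the
names. Choose a uniformly distributed $w'$ such that, off measure $C\delta$,
its bits $b$ are the first $q'$ bits of $\rho(x)$, and its name bits code the
name of $x$. This completes the new stage.

\stage{5th stage: Proof of (b), (c) and (d).}
Under $\lambda'$ we have $x=T_tx_0$, where $t=N's'$ is independent of $x_0$.
With probability at least $1-\beta$, the old coordinates of the point of
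$\T^{29}$ satisfy
\begin{equation}\label{pos}
s=\{t/N+e\},\quad r=s'+O(1/K),\quad y=b^*+at/N'+O(2^{-q'}),
\end{equation}
and $K\tau=j=\lfloor t/N+e\rfloor$. By the choice of $L$, and because the
$C_i$ move little measure, we may add
\[
\pi(\xi)=w(T_{N(j-e)}x_0)=w(T_{-Ns}x).
\]
Under $\lambda$ the relation $\pi(\xi)=w(T_{-Ns}x)$ also holds, and $x$ is
independent of the uniform variables $(s,r,y)$. Suppose that $b$ were uniform
and independent of $x_0$. Then, for $K$ large, \eqref{pos} would give to $x$,
$s$ and the first $q$ bits of $(r,y)$ the same joint law as under $\lambda$,
up to $C\delta$. Only finitely many events are involved in (b). So near
independence of $b$ from a fine enough $\mathcal A$ suffices, and (b) follows.

Off measure $C\delta$, the point avoids all layers, $\tau$ is in the core of
some $J_i$, and $g,L,C_i$ act by the prescribed translations. Then all old
coordinates are determined within $C2^{-q'}$ by
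$(s',\varphi',r',\pi'(\xi'),\zeta')$. This gives (c).

By \eqref{pos}, $(s,y)$ is within $C2^{-q'}$ of $\rho(x)$. So $x$ determines
the first $q$ bits of $s$ and $y$. Together with $s'$, it determines $x_0$,
hence $\pi(\xi)$, and also the first $q$ bits of $r$. Finitely many digits of
$s'$ suffice, up to a further error $\delta$. Conversely, $s'$ and the name
bits determine $\cP(x)$, by the choice of $\Delta$. This gives (d).

\stage{6th stage: Proof of (e).}
Every orbit of $\hat G_*u$ is the image under $\hat G$ of an orbit of $u$.
Along the latter, $s-Kr$ and $z_0=(\varphi,\xi,\zeta)$ are constant. Discard
the index $i$, if any, with $\psi_i(s-Kr)-(s-Kr)\notin\Z$. Discard also the
indices with $L(z_0)\in E_i$, which are few by \eqref{few}. For any other $i$,
the point $C_iL(z_0)=(y_i,\xi_i)$ has $d_i(\xi_i)\le2\sqrt\eta$. Outside the
window, $K\tau$ is an integer $j$ that increases by one at each turn of $s$.
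Over the core of $J_i$ the orbit then has $r=j/K+O(1/K)$, $y=y_i+aj/K$ and
$\xi=Z^j\xi_i$. So its average of $F\circ H$ over $r\in J_i$ is within
$C\sqrt\eta$ of $\bar f_i$. Summing over $i$ gives (e).
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta_n=2^{-n}\delta_0$, with $\delta_0$ small. Let $(F_n)$ list
infinitely often each member of a countable dense set of $1$-Lipschitz
functions with values in $[0,1]$. Start from any stage with $H={\rm id}$, the
trivial partitions, and $\eta_0$ equal to the diameter of the torus.

Apply Proposition~\ref{step} repeatedly, with $\eta_{n+1}=C\delta_n$. Take for
$\cQ^+$ a refinement of $\cQ_n$ with atoms of diameter at most $\eta_{n+1}$.
Let $\cQ_{n+1}$ be its join with the $0$-readable partition and the digits of
$s'$ that appear in (d). The number of these digits is the next $q_0$. Take
increasing partitions $\cP_n$ that generate the $\sigma$-algebra of $X$, such
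that the functions of $x$ in (d) are $\cP_{n+1}$-measurable. The errors
$\beta_n$ are summable.

Each $\epsilon$ is chosen after the preceding stage and the next accuracy are
known. So, by (a), we can make $v_n$ converge in $C^1$ to a divergence-free
field $v$. We can also make $v-v_n-H_{n*}V_n$ as small as we wish in terms of
stage $n$.

By (b), the joinings $\lambda_n$ converge on rectangles to a joining $\lambda$
of $\mu$ and Lebesgue measure. The map $T_t\times v_n^t$ changes $\lambda_n$
by at most $2|t|/N_n$, and $v_n^t\to v^t$ uniformly. So $\lambda$ is invariant
under $T_t\times v^t$. By (b) and (d), up to errors that tend to zero under
$\lambda$, the partition $\cP_n$ is a function of $\cQ_{n+1}$. Likewise
$\cQ_n$ is a function of $\cP_{n+1}$ and of some digits of $s_{n+1}$, and
these digits are a function of $\cP_{n+2}$. Hence the two $\sigma$-algebras
coincide modulo $\lambda$, which is therefore the graph of an isomorphism.
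This proves part (a).

For part (b), use the coordinates of stage $n+1$. The field $V_{n+1}$ vanishes
outside the window and does not move $s$. Thus every orbit of $v$ spends a
fraction at most $3\delta_{n+1}$ of its time in the window. Between two
passages it stays as close as we wish to an orbit of $v_{n+1}$. By
Proposition~\ref{step}(e), every invariant probability $\nu$ of $v$ satisfies
\[
\Bigl|\int F_n\,d\nu-\int F_n\Bigr|\le\beta_n+C\delta_{n+1}.
\]
So $\nu$ is Lebesgue measure. Every orbit closure carries an invariant
probability, and is therefore the whole torus.
\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
D.~V. Anosov and A.~B. Katok (1970). New examples in smooth ergodic theory.
Ergodic diffeomorphisms. \emph{Trans. Moscow Math. Soc.} 23.

P. Arnoux, D.~S. Ornstein and B. Weiss (1985). Cutting and stacking, interval
exchanges and geometric models. \emph{Israel J. Math.} 50.

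V.~E. Bene\v s (1965). \emph{Mathematical Theory of Connecting Networks and
Telephone Traffic}. Academic Press.

R. Bowen (1975). A horseshoe with positive measure. \emph{Invent. Math.} 29.

R. Burton and A. Rothstein (1977). Isomorphism theorems in ergodic theory.
Technical report, Oregon State University.

M. Denker and E. Eberlein (1974). Ergodic flows are strictly ergodic.
\emph{Adv. Math.} 13.

A. Fathi and M. Herman (1977). Existence de diff\'eomorphismes minimaux.
\emph{Ast\'erisque} 49.

B. Fayad and A. Katok (2004). Constructions in elliptic dynamics.
\emph{Ergodic Theory Dynam. Systems} 24.

K. Jacobs (1970). Lipschitz functions and the prevalence of strict ergodicity
for continuous-time flows. \emph{Lecture Notes in Math.} 160.

A.~V. Kochergin (1975). On mixing in special flows over a shifting of segments
and in smooth flows on surfaces. \emph{Mat. Sb.} 96.

A.~G. Kushnirenko (1965). An upper bound for the entropy of a classical
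dynamical system. \emph{Dokl. Akad. Nauk SSSR} 161.

D.~A. Lind (1975). Locally compact measure preserving flows.
\emph{Adv. Math.} 15.

D.~A. Lind and J.-P. Thouvenot (1977). Measure-preserving homeomorphisms of
the torus represent all finite entropy ergodic transformations.
\emph{Math. Systems Theory} 11.

J. Moser (1965). On the volume elements on a manifold.
\emph{Trans. Amer. Math. Soc.} 120.

J. von Neumann (1932). Zur Operatorenmethode in der klassischen Mechanik.
\emph{Ann. of Math.} 33.

OpenAI (2026). A zero-entropy system without a smooth positive-volume model.
Preprint, github.com/openai/math.

A. Quas and T. Soo (2016). Ergodic universality of some topological dynamical
systems. \emph{Trans. Amer. Math. Soc.} 368.

D. Slepian and J.~K. Wolf (1973). Noiseless coding of correlated information
sources. \emph{IEEE Trans. Inform. Theory} 19.
\par}
\end{document}
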